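\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,booktabs,cite}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{^{\mathrm{T}}}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Round-optimal Decentralized Nonsmooth Optimization Using Event-triggered Broadcasting of Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast $n$ agents on a network of diameter $D$ can minimize a sum of private convex Lipschitz functions on $\R^d$ to high accuracy, and how much they must transmit to do so. Cutting-plane methods need about $Dd$ rounds and $d$ vectors per agent. Interior-point methods need about $D\sqrt{nd}$ rounds and exchange full matrices. We give a deterministic event-triggered algorithm that needs $\tO(D\sqrt d)$ rounds while each agent broadcasts only $\tO(d)$ vectors, that is, $\tO(d^2)$ bits. The bounds hold on every connected graph, require neither smoothness nor strong convexity, and depend only polylogarithmically on $n$ and on the inverse accuracy. The main tool is a multiscale smoothing of an arbitrary convex function whose curvature varies slowly, in a sense that is preserved under summation over agents. We also show that, on every graph, the number of rounds is optimal up to polylogarithmic factors among algorithms that make quasi-polynomially many subgradient queries, even if their messages are unlimited.
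\end{abstract}

\section{Introduction}
A decentralized optimization method spends two resources: the rounds that pass before the agents agree on a solution, and the data that each agent transmits. Event-triggered communication aims to reduce the second without increasing the first. This paper asks how far both can be reduced when the private objectives are general convex functions.

Most decentralized methods are of first order. For nonsmooth objectives, proximal and primal-dual schemes \cite{pgextra,lan,scaman} reach accuracy $\epsilon$ in a number of rounds proportional to $1/\epsilon$. Communication-censored ADMM \cite{coca} lets an agent stay silent while its iterate changes little. Liu, Li and Shi \cite{source} proved that an event-triggered linearized augmented Lagrangian method keeps the $O(1/k)$ rate for composite problems, and converges linearly for smooth strongly convex ones. Their savings in communication are shown numerically, and they leave open a bound on the communication needed for a given accuracy. Gaussian smoothing with acceleration gives $\tO(d^{1/3}\epsilon^{-2/3})$ sequential steps \cite{bjlls}, which is still polynomial in $1/\epsilon$.

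In another line of research, the dependence on $1/\epsilon$ is logarithmic. Cutting-plane methods, whose communication cost was first studied by Tsitsiklis and Luo \cite{tl}, use $\tO(d)$ vectors per agent, but in $\tO(d)$ sequential exchanges. The refinements in \cite{djlpy,ghadiri} exploit objectives that depend on few coordinates and remain sequential. Interior-point methods with one universal or entropic barrier per agent \cite{nn,be} take $\tO(\sqrt{nd})$ Newton steps, which is no improvement once $n\ge d$. For linear programs, Lee and Sidford \cite{ls} removed the dependence on the number of constraints, and \cite{ghadiri} gives a distributed implementation with few bits. Extending such weighted barriers to general convex blocks is raised as an open question in \cite{dly}. \emph{Two questions therefore remain: 1) Can arbitrary convex objectives be minimized in about $\sqrt d$ network-wide exchanges, however many agents there are? 2) Can event-triggering achieve this with no more communication than the sequential cutting-plane method?}

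We answer both questions positively.
1) We construct a smoothing of a convex function, built from logarithmically many proximal averages, that each agent computes alone. Its derivatives obey bounds weighted by the agent's own curvature (Theorem~\ref{thm:smooth}). Such bounds add over agents without any loss in $n$.
2) We follow the central path of the smoothed problem, and each agent broadcasts only those eigendirections of its change in curvature that exceed a threshold. This takes $\tO(D\sqrt d)$ rounds and $\tO(d)$ vectors per agent (Theorem~\ref{thm:main}).
3) We prove a lower bound on the rounds that matches up to polylogarithmic factors (Theorem~\ref{thm:lower}).
To our knowledge, no published method for general convex objectives and $n\ge d$ uses $o(d)$ exchanges at high accuracy, whatever the length of its messages. The result is one of complexity theory. The logarithmic factors are large, the local computation is quasi-polynomial, and no simulations are reported.

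The notation is as follows. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_*$ for the nuclear norm. A \emph{pair} $S=(u,\Delta)$ consists of a vector and a symmetric matrix, and
\[
\langle S,S'\rangle=u\T u'+\tr(\Delta\Delta'),\qquad \|S\|^2=\langle S,S\rangle,\qquad \|S\|_\infty=\max\{\|u\|,\|\Delta\|\}.
\]
For even $q$, $\|S\|_q^q=\|u\|^q+\tr\Delta^q$. For $M\succeq0$, $\|\Delta\|_M^2=\tr(\Delta M\Delta)$ and $\|S\|_M^2=u\T Mu+\|\Delta\|_M^2$. The vectors $G,G_0,G_1,\dots$ are independent standard Gaussians in $\R^d$. The letter $c$ denotes absolute constants, and $\tO$ hides powers of $\log(nd/\epsilon)$.

\section{Problem Statement and Preliminaries}
\subsection{Problem statement}
There are $n\ge2$ agents, and agent $i$ knows only $f_i:\R^d\to\R$. Given $0<\epsilon\le1/2$, every agent must output an $\epsilon$-minimizer of
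\begin{equation}\label{problem}
F(x)=\sum_{i=1}^n f_i(x).
\end{equation}
\begin{assumption}\label{a:f}
Each $f_i$ is convex and $1$-Lipschitz, and $F$ has a minimizer $x^*$ with $\|x^*\|\le1$.
\end{assumption}
Any other Lipschitz constant or radius is absorbed into $\epsilon$ by scaling, and so affects only logarithms.
\begin{assumption}\label{a:g}
The communication graph is undirected and connected, with diameter $D$. The agents know $n,d,\epsilon,D$ and their places in a rooted spanning tree of depth at most $D$.
\end{assumption}
Time proceeds in synchronous rounds. In each round an agent computes locally and may broadcast a finite string of bits to its neighbors. Relayed data are charged to the agent that relays them.

\subsection{Multiscale smoothing of a convex function}
For $w,\sigma>0$ and a convex function $h$, define
\begin{equation}\label{level}
(\mathcal T_{w,\sigma}h)(\xi)=\min_{\E\eta=0}\ \E\Big[h(\xi+\sigma G+\eta)+\frac w2\|\eta\|^2\Big],
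\end{equation}
where $\eta$ ranges over square-integrable functions of $G$. This is a proximal average \cite{bglw} of Gaussian translates of $h$. It is Gaussian smoothing in which the sample may be moved at price $w$, provided that its mean is kept.

Fix $\nu>0$, $w_0>0$ and an integer $K\ge1$. Put
\[
w_j=2^{-j}w_0,\qquad \sigma_0=1,\qquad \sigma_1=\dots=\sigma_K=\frac1{4\sqrt K}.
\]
Let $f$ be convex and $1$-Lipschitz, and let $\hat f(x)=\E f(x+\nu G)$. Then $f\le\hat f\le f+\nu\sqrt d$ and $0\preceq\nabla^2\hat f\preceq I/\nu$. For a center $x\in\R^d$ and an invertible matrix $C$, define
\begin{equation}\label{nested}
h_{K+1}(\xi)=\hat f(x+C\xi),\qquad h_j=\mathcal T_{w_j,\sigma_j}h_{j+1}\quad(j=K,\dots,0),\qquad \Psi(x,C)=h_0(0).
\end{equation}
Start from $X_{-1}=0$ and set $X_j=X_{j-1}+\sigma_jG_j+\eta_j$, where $\eta_j$ attains the minimum defining $h_j(X_{j-1})$. With $X=X_K$ and $p=\nabla h_{K+1}(X)$, the \emph{slope} and the \emph{curvature} of $f$ at $(x,C)$ are
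\[
\theta=\E p,\qquad W=\E[pX\T].
\]
Lemma~\ref{l:mart} shows that $W$ is symmetric and positive semidefinite.

A pair $S=(u,\Delta)$ defines the curve $s\mapsto(x+sCu,\,Ce^{s\Delta})$, and a dot denotes the derivative along it at $s=0$. The envelope theorem gives
\begin{equation}\label{envelope}
\dot\Psi=\theta\T u+\tr(W\Delta).
\end{equation}
Thus $(\theta,W)$ is the gradient of $\Psi$ in the coordinates set by $C$. The role of the Hessian is played by the linear map
\[
\mathcal HS=(\dot\theta-\Delta\theta,\ \dot W).
\]

\begin{remark}
Plain Gaussian smoothing is too sensitive for our purpose. For the function $\sqrt d\max\{\|\xi\|-\sqrt d,0\}$, dilating the Gaussian by $1+1/\sqrt d$ is a change of Frobenius norm one. It changes the smoothed Hessian by a constant factor in all $d$ directions. The levels in \eqref{nested} remove this effect, whatever the scale of the curvature.
\end{remark}

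\section{Algorithm Development}
\subsection{Development of the event-triggered path-following algorithm}
Let $\lambda=c_0\log(nd/\epsilon)$, where $c_0$ is a sufficiently large absolute constant. Set
\begin{gather*}
\rho=\frac\epsilon2,\qquad \nu=\frac{\epsilon}{4n\sqrt d},\qquad \beta_0=\frac{\rho}{n^2\lambda^{20}},\qquad \bar\beta=\frac{16d}\epsilon,\qquad w_0=\frac{64}{\nu\rho\beta_0},\\
\alpha=\lambda^{-8},\qquad \gamma=\frac{\lambda^{-10}}{\sqrt d},\qquad \zeta=\frac{\lambda^{-9}}n,\qquad q=2\lceil\log_2(d+1)\rceil+2 .
\end{gather*}
Let $K$ be the least integer with $w_K\le1/(\lambda n\bar\beta)$. Let $\beta_k=(1+\gamma)^k\beta_0$, and let $T$ be the first $k$ with $\beta_k\ge8d/\epsilon$. The numbers $K$, $q$ and $\log(\bar\beta/\beta_0)$ are all $O(\log(nd/\epsilon)+\log\lambda)$. By the choice of $c_0$ we may therefore assume that $\lambda$ exceeds any fixed multiple of them, and that
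\[
T\le\lambda^{11}\sqrt d,\qquad 1+\log_2T\le\lambda .
\]

Write $\Psi_i,\theta_i,W_i$ for the quantities of agent $i$. We add a regularizer known to all agents, with index $0$:
\[
\Psi_0=\frac\rho2\big(\|x\|^2+\|C\|_F^2\big),\qquad \theta_0=\rho C\T x,\qquad W_0=\rho C\T C .
\]
Let $\Phi=\sum_{i=0}^n\Psi_i$. As $\beta$ grows, the algorithm tracks a stationary point of $\beta\Phi(x,C)-\log|\det C|$. By \eqref{envelope}, the gradient of this function is the \emph{residual}
\begin{equation}\label{residual}
R(x,C,\beta)=\Big(\beta\sum_{i=0}^n\theta_i,\ \ \beta\sum_{i=0}^nW_i-I\Big).
\end{equation}
The step is taken along the negative of
\[
J(r,\Gamma)=\big(\|r\|^{q-2}r,\ \Gamma^{q-1}\big),
\]
evaluated at an estimate of $R$. This direction concentrates on the largest eigenvalues of the residual, so the estimate need only be accurate in spectral norm.

We next describe the triggering rule. For $k\ge1$, let $\ell_k$ be the largest power of two dividing $k$. Let $k^-=k-\ell_k$ be the \emph{checkpoint} of $k$, and let $m_k=\lceil\lambda^2\ell_k\sqrt d\rceil$. With $M_{i,k}=\beta_kW_i(x_k,C_k)$, agent $i$ forms its deviation from the checkpoint and adds the reports of its children in the tree:
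\begin{equation}\label{deviation}
Z_{i,k}=M_{i,k}-M_{i,k^-}+\sum_{j\text{ child of }i}\tilde Z_{j,k}.
\end{equation}
Let $(\kappa_a,v_a)$ be orthonormal eigenpairs of $Z_{i,k}$ with $|\kappa_1|\ge|\kappa_2|\ge\cdots$, and put $\kappa_a=0$ for $a>d$. Direction $a$ is \emph{triggered} if
\begin{equation}\label{trigger}
|\kappa_a|>E_{i,k}:=\max\{\zeta,\ |\kappa_{m_k+1}|\}.
\end{equation}
For each triggered direction the agent broadcasts $\sgn\kappa_a$ and the vector $(|\kappa_a|-E_{i,k})^{1/2}v_a$. These data represent the matrix
\[
\sum_{a\text{ triggered}}\sgn(\kappa_a)\,(|\kappa_a|-E_{i,k})\,v_av_a\T .
\]
The vectors are rounded so that this matrix changes by at most $\zeta$ in nuclear norm, and the result is $\tilde Z_{i,k}$. No curvature data are sent when $\|Z_{i,k}\|\le\zeta$. The full method is Algorithm~\ref{alg}.

\begin{algorithm}[h]
\caption{Event-triggered path-following algorithm}\label{alg}
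\begin{algorithmic}[1]
\STATE Every agent sets $x_0=0$, $C_0=(\rho\beta_0)^{-1/2}I$ and $\tilde M_0=0$.
\FOR{$k=0,\dots,T-1$}
\STATE Each agent $i$ evaluates $\theta_i$ and $W_i$ at $(x_k,C_k)$.
\STATE From the leaves to the root, agent $i$ adds $\beta_k\theta_i$ to the partial sums of its children and broadcasts the result, rounded to within $\zeta$. If $k\ge1$, it also broadcasts the directions triggered by \eqref{trigger}.
\STATE The root's sum $\tilde\theta_k$ and report $\tilde Z_{\mathrm{root},k}$ are relayed down the tree. If $k\ge1$, every agent sets $\tilde M_k=\tilde M_{k^-}+\tilde Z_{\mathrm{root},k}$.
\STATE Every agent forms $\tilde R_k=(\tilde\theta_k+\beta_k\theta_0,\ \tilde M_k+\beta_kW_0-I)$ and
\[
(u,\Delta)=-\alpha J(\tilde R_k)/\|J(\tilde R_k)\|\qquad(\text{zero if }\tilde R_k=0).
\]
\STATE Every agent sets $x_{k+1}=x_k+C_ku$ and $C_{k+1}=C_ke^{\Delta}$.
\ENDFOR
\STATE Output $x_T$.
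\end{algorithmic}
\end{algorithm}

\subsection{Connection with earlier methods}
As in \cite{source}, all agents act on the same broadcast estimates, and a transmission is caused by a deviation that exceeds a threshold. Here the deviation is that of the curvature, and it is tested direction by direction.

Several ingredients are borrowed. Minimizing a smoothed objective minus a log-determinant is the principle of Gaussian variational inference \cite{cb}. Controlling a residual through a soft maximum, and refreshing data at dyadic times, come from robust interior-point methods \cite{ls,cls,dly}. The shrinkage in \eqref{trigger} is a signed version of Frequent Directions \cite{liberty}. Compressed Hessian corrections appear in FedNL \cite{fednl}. Frobenius-norm control of the Hessian of a barrier is the strong self-concordance of \cite{llv}. Vladu \cite{vladu} used it to run an interior-point method with few gradient evaluations, given such a barrier for the whole feasible set. The new ingredient is the construction \eqref{nested}, which provides this kind of control separately for each term of a sum.

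\section{Main Results}
\subsection{Regularity of the smoothing}
\begin{theorem}\label{thm:smooth}
Let $f$ be convex and $1$-Lipschitz, let $\|C\|^2\le\nu w_0/16$, and put $\bar W=W+w_KI$. For all pairs $S,S'$,
\begin{align}
|\langle\mathcal HS,S'\rangle|&\le cK\,\|S\|_{\bar W}\|S'\|_{\bar W},\label{upper}\\
\|S\|_W^2&\le cK\big(\langle\mathcal HS,S\rangle+w_K\|S\|^2\big).\label{lower}
\end{align}
\end{theorem}
\begin{proof}
See Appendix A.
\end{proof}
The dimension does not appear in these bounds, and both are weighted by the curvature of $f$ itself. They can therefore be summed over any number of functions. Wherever the residual \eqref{residual} is small, the joint problem in $(x,C)$ then has condition number $O(K^2)$.

\subsection{Rounds and communication for general convex objectives}
\begin{theorem}\label{thm:main}
Under Assumptions~\ref{a:f} and~\ref{a:g}, Algorithm~\ref{alg} gives all agents the same point $x_T$, and
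\[
F(x_T)-F(x^*)\le\epsilon .
\]
It uses at most $2\lambda^{11}D\sqrt d$ rounds. Each agent broadcasts $O(\lambda^{14}d)$ vectors in total, with $O(\lambda)$ bits per entry. The same holds if every $\beta_k\theta_i$ and every symmetric $M_{i,k}$ is evaluated with an error of at most $\zeta$, in Euclidean and nuclear norm respectively.
\end{theorem}
\begin{proof}
See Appendix B.
\end{proof}
We make three comments on Theorem~\ref{thm:main}.

\emph{1) Comparison with other high-accuracy methods:} Table~\ref{tab} lists the costs when sums are formed over a spanning tree. Algorithm~\ref{alg} has the communication volume of the cutting-plane method and needs a factor $\sqrt d$ fewer rounds, up to logarithms.

\begin{table}[h]
\centering
\caption{Costs for general convex objectives, up to polylogarithmic factors}\label{tab}
\begin{tabular}{lll}
\toprule
Method & Rounds & Vectors per agent\\
\midrule
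Cutting planes \cite{tl} & $Dd$ & $d$\\
Newton steps with one barrier per agent \cite{nn,be} & $D\sqrt{nd}$ & $d\sqrt{nd}$\\
Algorithm~\ref{alg} with full matrices at every iteration & $D\sqrt d$ & $d^{3/2}$\\
Algorithm~\ref{alg} & $D\sqrt d$ & $d$\\
\bottomrule
\end{tabular}
\end{table}

\emph{2) Effect of triggering:} In one iteration the curvatures of all agents together change by $\tO(\sqrt d)$ in nuclear norm. The rule \eqref{trigger} turns this into $\tO(\sqrt d)$ transmitted directions per agent and iteration on average, instead of $d$. The number of iterations is unaffected.

\emph{3) Necessity of $d^2$ bits:} Order $d^2$ bits are known to be necessary for finding an approximate null vector with one-way communication \cite{dks}, and for solving linear systems exactly with interaction \cite{vww}. Neither result covers interactive protocols at our accuracy, and we prove no lower bound on bits. Our claim of optimality concerns the rounds.

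\subsection{Optimality of the number of rounds}
An agent with unlimited messages could simply send a description of its objective. To obtain a lower bound that allows unlimited messages, we count queries to an oracle that returns the value and a subgradient of the agent's own objective. Algorithm~\ref{alg} fits this model.

\begin{proposition}\label{prop}
With $\exp(O(\log^2(nd/\epsilon)))$ oracle queries per agent and private randomness, all evaluations in Algorithm~\ref{alg} can be made to the accuracy required in Theorem~\ref{thm:main}, with probability at least $0.99$.
\end{proposition}

\begin{theorem}\label{thm:lower}
Fix any connected graph of diameter $D$, and let $\epsilon\le1/(16d)$. Consider a randomized algorithm in which each agent makes at most $Q$ oracle queries, with arbitrary adaptivity and messages of any length. Suppose that for all objectives satisfying Assumption~\ref{a:f}, and all subgradient oracles, every agent outputs an $\epsilon$-minimizer with probability at least $1/2$. Then the algorithm needs at least
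\[
D\left(\frac16\sqrt{\frac{d}{\ln(16(Q+1)d)}}-3\right)
\]
rounds.
\end{theorem}
\begin{proof}
Both statements are proved in Appendix C.
\end{proof}
Consequently, if $\epsilon\le1/(16d)$ and $n$ and $1/\epsilon$ are polynomial in $d$, the round complexity of \eqref{problem} with quasi-polynomially many queries is $D\sqrt d$ on every graph, up to polylogarithmic factors. The proof of Theorem~\ref{thm:lower} combines the alternating chain of \cite{as,scaman} with a simplified form of the wall function of \cite{bjlls}.

\section{Conclusion}
For general convex objectives, the optimal number of rounds can be attained with the communication volume of a sequential cutting-plane method, up to polylogarithmic factors. This rests on a smoothing whose regularity adds over agents, and on triggering its curvature direction by direction. It remains open whether the local computation can be made polynomial, and whether the dependence on accuracy can be reduced to a single factor $\log(1/\epsilon)$.

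\appendices
\section{}
We first study one level of the smoothing. For $A\succeq0$, let $\sat_w(A)=wA(wI+A)^{-1}$.

\begin{lemma}\label{l:level}
Let $h$ be convex, with bounded derivatives of every positive order and $\nabla^2h\preceq aI$. Then $\mathcal T h=\mathcal T_{w,\sigma}h$ has the same properties. Fix $\xi$, let $\eta$ attain \eqref{level}, and put
\[
X=\xi+\sigma G+\eta,\qquad p=\nabla h(X),\qquad A=\nabla^2h(X),\qquad U=\E\sat_w(A).
\]
Then
\begin{gather*}
\nabla\mathcal Th(\xi)=\E p,\qquad w\eta=\E p-p,\qquad \sat_w(\nabla^2\mathcal Th(\xi))=U,\\
-w\,\E[\eta G\T]=\sigma U,\qquad w^2\,\E[\eta\eta\T]\preceq\sigma^2\,\E[\sat_w(A)^2].
\end{gather*}
\end{lemma}
\begin{proof}
Let $e(y)=\min_v\{h(v)+\frac w2\|v-y\|^2\}$, with minimizer $\pi(y)$. Then
\[
\nabla e(y)=\nabla h(\pi(y))=w(y-\pi(y)),\qquad \nabla^2e(y)=\sat_w(\nabla^2h(\pi(y))).
\]
The map $y\mapsto\E\pi(y+\sigma G)$ has the symmetric Jacobian $I-\E\nabla^2e(y+\sigma G)/w\succeq\frac w{w+a}I$, so it is a diffeomorphism of $\R^d$. Let $y$ be the preimage of $\xi$, and take $X=\pi(y+\sigma G)$. Then $\E X=\xi$ and $\eta=(\E p-p)/w$. Hence $p+w\eta$ is constant, which is the optimality condition of the strongly convex problem \eqref{level}.

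The envelope theorem gives $\nabla\mathcal Th(\xi)=\E p=\E\nabla e(y+\sigma G)$. Differentiating through $y$ gives $\nabla^2\mathcal Th(\xi)=U(I-U/w)^{-1}$, which is the third identity. Since $0\preceq U\preceq\frac{wa}{w+a}I$, this Hessian lies between $0$ and $aI$. The higher derivatives are bounded by the implicit function theorem. The last two claims follow from Gaussian integration by parts and the Gaussian Poincar\'e inequality, applied to $G\mapsto p=\nabla e(y+\sigma G)$.
\end{proof}

The same formulas show that all objects in \eqref{nested} depend smoothly on $(x,C)$, with derivatives of polynomial growth in the Gaussian variables. We may therefore differentiate under expectations, keeping $G_0,\dots,G_K$ fixed.

Let $\E_j$ denote expectation given $G_0,\dots,G_j$, and $\E_{-1}=\E$. Define
\[
U_j=\sat_{w_j}(\nabla^2h_j(X_{j-1})),\qquad V_j=U_j/w_j,\qquad B=\sum_{j=0}^Kw_j\E[\eta_j\eta_j\T],\qquad H=\nabla^2h_0(0).
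\]
Note that $0\preceq V_j\preceq I$ and that $U_0$ is deterministic. Applying Lemma~\ref{l:level} at each level gives $\E_{j-1}\eta_j=0$ and
\begin{equation}\label{kkt}
p=\theta-\sum_{j=0}^Kw_j\eta_j,\qquad V_j=-\sigma_j^{-1}\E_{j-1}[\eta_jG_j\T].
\end{equation}

\begin{lemma}\label{l:mart}
Let $\chi(v)=v^2/(2-v)$. For every $(x,C)$,
\begin{equation}\label{ladder}
\E U_j=w_K\E V_K+\sum_{k=j+1}^Kw_k\E\chi(V_k),\qquad W=\sum_{j=0}^K\sigma_j^2\,\E U_j-B\succeq0,
\end{equation}
and $\|\theta\|\le\|C\|$, $\|W\|\le2\|C\|$. If $\|C\|^2\le\nu w_0/16$, then also
\begin{equation}\label{compare}
B\preceq W/7,\qquad U_0\preceq H\preceq2W\preceq4H,
\end{equation}
and for all $y\in\R^d$,
\begin{equation}\label{value}
f(x)\le\Psi(x,C)\le\hat f(y)-\theta\T C^{-1}(y-x)+2\tr W .
\end{equation}
\end{lemma}
\begin{proof}
For scalars $a\ge0$ and $v=\sat_w(a)/w$, one has $\sat_{2w}(a)=2wv/(2-v)=w(v+\chi(v))$. Since $w_j=2w_{j+1}$, Lemma~\ref{l:level} gives
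\[
U_j=\E_{j-1}\sat_{w_j}(\nabla^2h_{j+1}(X_j))=\E_{j-1}\big[U_{j+1}+w_{j+1}\chi(V_{j+1})\big]\qquad(j<K).
\]
This proves the first identity in \eqref{ladder}, and shows that $\E U_j\preceq U_0$. The second identity follows from \eqref{kkt}, from $X=\sum_j(\sigma_jG_j+\eta_j)$, and from the orthogonality of martingale differences.

Lemma~\ref{l:level} and $\sat_w(A)\preceq wI$ give $w_j\E[\eta_j\eta_j\T]\preceq\sigma_j^2\E U_j$. Hence $0\preceq W\preceq\frac{17}{16}U_0$. The norm bounds follow from $\|p\|\le\|C\|$ and $U_0=\E[pG_0\T]$.

Now let $\|C\|^2\le\nu w_0/16$. Then every $\nabla^2h_j\preceq(w_0/16)I$, so Lemma~\ref{l:level} gives the stronger bound $w_0\E[\eta_0\eta_0\T]\preceq U_0/16$. The other levels contribute at most $K\sigma_1^2U_0=U_0/16$ to $B$. Thus $B\preceq U_0/8$ and $W\succeq\frac78U_0$. Also $H=U_0(I-U_0/w_0)^{-1}$ lies between $U_0$ and $\frac{16}{15}U_0$. This proves \eqref{compare}.

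Finally, $\Psi=\E h_{K+1}(X)+\frac12\tr B$ and $\E X=0$. Jensen's inequality gives the left side of \eqref{value}. For the right side, take expectations in $\hat f(y)\ge h_{K+1}(X)+p\T(C^{-1}(y-x)-X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Fix $S=(u,\Delta)$ and put
\[
\mathcal E=\sum_{j=0}^Kw_j\E\|\dot\eta_j\|^2,\qquad \mathcal Q(S)=\langle\mathcal HS,S\rangle .
\]
The $\dot\eta_j$ are martingale differences, and $\dot X=\sum_j\dot\eta_j$.

\emph{Step 1: $\mathcal Q$ controls $\mathcal E$.} Differentiating $p$ gives
\[
\dot p-\Delta p=\nabla^2h_{K+1}(X)\,(u+\Delta X+\dot X).
\]
By convexity, $\E[(\dot p-\Delta p)\T(u+\Delta X+\dot X)]\ge0$. We expand this expression using
\[
\E[\dot p\T\dot X]=-\mathcal E,\qquad \tr(\dot W\Delta)=\E[\dot p\T\Delta X]+\E[p\T\Delta\dot X],
\]
where the first identity comes from \eqref{kkt}. The result is
\[
\mathcal Q(S)\ge\mathcal E+\|\Delta\|_W^2+2\,\E[p\T\Delta\dot X].
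\]
By \eqref{kkt}, $\E[p\T\Delta\dot X]=-\sum_jw_j\E[\eta_j\T\Delta\dot\eta_j]$, which is at most $\|\Delta\|_B\sqrt{\mathcal E}$ in absolute value. Since $2\|\Delta\|_B\sqrt{\mathcal E}\le\mathcal E/2+2\|\Delta\|_B^2$ and $B\preceq W/7$,
\begin{equation}\label{energy}
\mathcal Q(S)\ge\tfrac12\mathcal E+\tfrac12\|\Delta\|_W^2 .
\end{equation}

\emph{Step 2: $\mathcal E$ controls $\dot W$.} Let $Y$ be symmetric. For $k\ge1$, \eqref{kkt} and Bessel's inequality give $\|\dot V_k\|_F^2\le16K\,\E_{k-1}\|\dot\eta_k\|^2$. Therefore
\begin{equation}\label{bessel}
\sum_{k=1}^Kw_k\E\|\dot V_k\|_F^2\le16K\mathcal E .
\end{equation}
Work in an eigenbasis of $V_k$, with eigenvalues $v_a\in[0,1]$. The derivative of $\chi(V_k)$ is obtained by multiplying entry $(a,b)$ of $\dot V_k$ by the divided difference of $\chi$ at $v_a,v_b$. Since $0\le\chi'(v)\le3v$ on $[0,1]$, this factor is at most $3\max\{v_a,v_b\}$. Using also $v^2\le2\chi(v)$,
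\[
\Big|\tr\Big(Y\tfrac{d}{ds}\chi(V_k)\Big)\Big|\le3\sqrt{2\tr(Y^2V_k^2)}\,\|\dot V_k\|_F\le6\,\|Y\|_{\chi(V_k)}\|\dot V_k\|_F .
\]
By \eqref{ladder}, $\sum_{k\ge1}w_k\E\chi(V_k)\preceq U_0$. Differentiate the first identity in \eqref{ladder}, and apply the Cauchy--Schwarz inequality together with \eqref{bessel}. For every $j$,
\[
|\tr(Y\,\E\dot U_j)|\le4\sqrt{K\mathcal E}\,\big(\sqrt{w_K}\,\|Y\|_F+6\|Y\|_{U_0}\big).
\]
In addition, $|\tr(Y\dot B)|=2|\sum_jw_j\E[\eta_j\T Y\dot\eta_j]|\le2\|Y\|_B\sqrt{\mathcal E}$. The second identity in \eqref{ladder}, together with \eqref{compare} and \eqref{energy}, now yields
\begin{equation}\label{wdot}
|\tr(Y\dot W)|\le c\sqrt{K\mathcal Q(S)}\,\|Y\|_{\bar W}.
\end{equation}

\emph{Step 3: the two bounds.} For $S=(0,\Delta)$ and $Y=\Delta$, the left side of \eqref{wdot} equals $\mathcal Q(0,\Delta)$. Hence
\[
\mathcal Q(0,\Delta)\le cK\|\Delta\|_{\bar W}^2 .
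\]
Since $\Psi(x+Cu,C)=h_0(u)$, the vector part of $\mathcal H(u,0)$ is $Hu$, and $\mathcal Q(u,0)=u\T Hu$. By \eqref{energy}, $\mathcal Q$ is a nonnegative quadratic form. So
\[
\mathcal Q(S)\le2\mathcal Q(u,0)+2\mathcal Q(0,\Delta)\le cK\|S\|_{\bar W}^2 ,
\]
and \eqref{wdot} proves \eqref{upper} for $S'=(0,Y)$.

Next let $S'=(a,0)$. By \eqref{envelope}, equality of the mixed partial derivatives of $(t,s)\mapsto\Psi(x+tCa,Ce^{s\Delta})$ reads
\[
\langle\mathcal H(0,\Delta),(a,0)\rangle=\langle\mathcal H(a,0),(0,\Delta)\rangle .
\]
The right side has just been bounded. The remaining term is $a\T Hu$, and $H\preceq2W$. This proves \eqref{upper}.

For \eqref{lower}, use $u\T Wu\le2\mathcal Q(u,0)\le4\mathcal Q(S)+4\mathcal Q(0,\Delta)$. Here $\mathcal Q(0,\Delta)\le cK(\|\Delta\|_W^2+w_K\|S\|^2)$, and $\|\Delta\|_W^2\le2\mathcal Q(S)$ by \eqref{energy}.
\end{proof}

\section{}
Put $\delta=\lambda^{-3}$ and $\mathcal H_\Sigma=\sum_{i=0}^n\mathcal H_i$. For the regularizer, $\mathcal H_0S=(W_0u,\Delta W_0+W_0\Delta)$, which satisfies \eqref{upper} and \eqref{lower} directly. Throughout, $\beta_0\le\beta\le\bar\beta$.

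\begin{lemma}\label{l:cond}
If $\|R(x,C,\beta)\|_\infty\le1/2$, then $\|C\|^2\le\nu w_0/16$, and for every pair $S$,
\[
\|\beta\mathcal H_\Sigma S\|\le\frac\lambda2\|S\|,\qquad \langle\beta\mathcal H_\Sigma S,S\rangle\ge\frac2\lambda\|S\|^2,\qquad \sum_{i=1}^n\|\beta\dot W_i\|_*\le\frac\lambda2\sqrt d\,\|S\|.
\]
\end{lemma}
\begin{proof}
All $W_i\succeq0$, so $\beta\rho C\T C\preceq\frac32I$. This bounds $\|C\|$, and Theorem~\ref{thm:smooth} applies to every agent. Since $\beta(n+1)w_K\le2/\lambda$,
\[
\tfrac12I\preceq\beta\sum_{i=0}^nW_i\preceq\beta\sum_{i=0}^n\bar W_i\preceq2I .
\]
Summing \eqref{upper} and applying the Cauchy--Schwarz inequality gives $\|\beta\mathcal H_\Sigma S\|\le2cK\|S\|$. Summing \eqref{lower} gives $\frac12\|S\|^2\le cK(\langle\beta\mathcal H_\Sigma S,S\rangle+2\|S\|^2/\lambda)$.

For the last claim, choose symmetric $Y_i$ with $\|Y_i\|\le1$ and $\tr(Y_i\dot W_i)=\|\dot W_i\|_*$. By \eqref{upper},
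\[
\sum_i\|\beta\dot W_i\|_*\le cK\Big(\sum_i\beta\|S\|_{\bar W_i}^2\Big)^{1/2}\Big(\sum_i\beta\tr\bar W_i\Big)^{1/2}\le2cK\sqrt d\,\|S\| .
\]
All three claims follow because $\lambda$ exceeds a large multiple of $K$.
\end{proof}

\begin{lemma}\label{l:step}
Let $R_k=R(x_k,C_k,\beta_k)$. If $\|R_k\|_q\le\delta$ and $\|\tilde R_k-R_k\|_\infty\le\lambda^{-7}$, then $\|R_{k+1}\|_q\le\delta$ and
\begin{equation}\label{mass}
\sum_{i=1}^n\|M_{i,k+1}-M_{i,k}\|_*\le2\lambda^{-7}\sqrt d .
\end{equation}
\end{lemma}
\begin{proof}
Write $R=R_k$, and let $S=(u,\Delta)$ be the step, so that $\|S\|\le\alpha$. Follow the curve $(x_k+sC_ku,C_ke^{s\Delta})$ for $0\le s\le1$, with $\beta=\beta_k$ fixed. Its velocity in the current coordinates is $S(s)=(e^{-s\Delta}u,\Delta)$, and $\|S(s)-S\|\le2\alpha\|S\|$. The derivative of the residual is
\[
\beta\mathcal H_\Sigma S(s)+\Big(\Delta\,\beta\sum_i\theta_i,\ 0\Big).
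\]
As long as the residual has $\|\cdot\|_\infty\le2\delta$, Lemma~\ref{l:cond} shows that this derivative differs from $\beta\mathcal H_\Sigma S$ by at most $(\lambda\alpha+2\delta)\|S\|\le\|S\|/\lambda$. In particular its norm is at most $\lambda\|S\|$. Since $\delta+\lambda\alpha<2\delta$, the bound $2\delta$ persists up to $s=1$. The resulting change $Y$ of the residual satisfies
\begin{equation}\label{change}
\|Y\|\le\lambda\|S\|,\qquad \langle Y,S\rangle\ge\|S\|^2/\lambda .
\end{equation}
Raising $\beta$ by the factor $1+\gamma$ adds a further change $Y'$ with $\|Y'\|\le2\gamma\sqrt d=2\alpha/\lambda^2$. Thus $R_{k+1}=R+Y+Y'$ and $\|Y+Y'\|\le2\lambda\alpha$.

By Lemma~\ref{l:cond}, the motion along the curve contributes at most $\lambda\alpha\sqrt d$ to the left side of \eqref{mass}. The change of $\beta$ contributes at most $2\gamma d$. This proves \eqref{mass}.

If $\|R\|_q\le\delta/2$, then $\|R_{k+1}\|_q\le\delta/2+2\lambda\alpha\le\delta$. Suppose instead that $\|R\|_q>\delta/2$. The choice of $q$ gives $\|\cdot\|_q\le2\|\cdot\|_\infty$, so $\|R\|_\infty\ge\delta/4$. With $t=2q-2$ we have $\|J(R)\|=\|R\|_t^{q-1}\ge\|R\|_\infty^{q-1}$. Telescope the difference of the two matrix powers and apply H\"older's inequality for Schatten norms. Together with the mean value inequality for the vector part, this gives
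\[
\|J(\tilde R_k)-J(R)\|\le3q\lambda^{-7}\big(\|R\|_t+2\lambda^{-7}\big)^{q-2}\le24\lambda^{-3}\|J(R)\| .
\]
Hence $\|S\|=\alpha$, and the unit pair $J(R)/\|J(R)\|$ is within $48\lambda^{-3}$ of $-S/\alpha$. By \eqref{change},
\[
\langle J(R),Y+Y'\rangle\le\|J(R)\|\Big(-\frac\alpha\lambda+\frac{50\alpha}{\lambda^2}\Big)\le-\frac{\alpha}{2\lambda}\|R\|_\infty^{q-1}.
\]
The function $\|\cdot\|_q^q$ has gradient $qJ$. Its second derivative at a pair $P$, in a unit direction, is at most $q^2\|P\|_\infty^{q-2}$. Moreover $(\|R\|_\infty+2\lambda\alpha)^{q-2}\le2\|R\|_\infty^{q-2}$. Taylor's formula gives
\[
\|R_{k+1}\|_q^q-\|R\|_q^q\le q\alpha\|R\|_\infty^{q-2}\Big(-\frac\delta{8\lambda}+4q\lambda^2\alpha\Big).
\]
The bracket is at most $-\lambda^{-4}/8+4\lambda^{-5}$, which is negative.
\end{proof}

\begin{lemma}\label{l:track}
If \eqref{mass} holds at all iterations before $k$, then $\|\tilde R_k-R_k\|_\infty\le\lambda^{-7}$.
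\end{lemma}
\begin{proof}
The error in the vector part is at most $2n\zeta\le\lambda^{-7}$, including evaluation errors. For the matrix part, assume first that evaluations are exact, and let $k\ge1$. Let $\tau_i$ be the number $|\kappa_{m_k+1}|$ of agent $i$. Shrinkage lowers each of the $m_k$ largest absolute eigenvalues by at least $\tau_i$. Therefore
\[
\|\tilde Z_{i,k}-Z_{i,k}\|\le\tau_i+2\zeta,\qquad \|\tilde Z_{i,k}\|_*\le\|Z_{i,k}\|_*-m_k\tau_i+\zeta .
\]
Insert \eqref{deviation} into the second inequality and sum over the tree. The nuclear norms of the intermediate reports cancel, leaving
\[
m_k\sum_i\tau_i\le\sum_i\|M_{i,k}-M_{i,k^-}\|_*+n\zeta\le2\lambda^{-7}\ell_k\sqrt d+n\zeta .
\]
Summing the first inequality over the tree now gives
\[
\Big\|\tilde Z_{\mathrm{root},k}-\sum_i(M_{i,k}-M_{i,k^-})\Big\|\le\sum_i\tau_i+2n\zeta\le5\lambda^{-9}.
\]
Evaluation errors change both the sum being estimated and the total nuclear norm by at most $2n\zeta$. They raise this bound to at most $9\lambda^{-9}$.

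The same bound holds at every earlier iteration, and the chain $k,k^-,(k^-)^-,\dots$ reaches $0$ in at most $\lambda$ steps. By Lemma~\ref{l:mart}, $\|\sum_iM_{i,0}\|\le2n\beta_0\|C_0\|=2\lambda^{-10}$. The total error is thus at most $9\lambda^{-8}+2\lambda^{-10}\le\lambda^{-7}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At $k=0$ we have $\theta_0=0$ and $\beta_0W_0=I$. Lemma~\ref{l:mart} then gives $\|R_0\|_\infty\le2\lambda^{-10}$, so $\|R_0\|_q\le\delta$. By Lemmas~\ref{l:step} and~\ref{l:track} and induction, $\|R_k\|_q\le\delta$ for all $k\le T$.

\emph{Accuracy.} Write $(x,C,\beta)=(x_T,C_T,\beta_T)$, and consider $\varphi(u)=\beta\Phi(x+Cu,C)$ on the ball $\|u\|\le\lambda^{-2}$. By Lemma~\ref{l:cond} and continuity along rays, the residual has $\|\cdot\|_\infty\le\delta+1/\lambda\le1/2$ throughout this ball. Hence $\nabla^2\varphi\succeq(2/\lambda)I$ there.

Since $\|\nabla\varphi(0)\|\le\delta$, the radial derivative of $\varphi$ on the boundary is at least $2\lambda^{-3}-\delta>0$. So $\varphi$ has an interior minimizer $u^\circ$, and $\varphi(0)\le\varphi(u^\circ)+1$. At $x^\circ=x+Cu^\circ$ we have
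\[
\sum_{i=0}^n\theta_i=0,\qquad \beta\sum_{i=0}^n\tr W_i\le\frac{3d}2 .
\]
Apply the right side of \eqref{value} at $x^\circ$ with $y=x^*$. The same inequality holds for $\Psi_0$, with $\hat f(y)$ replaced by $\rho\|y\|^2/2$. The slopes cancel in the sum. Using the left side of \eqref{value} at $x$,
\[
F(x)\le\Phi(x,C)\le\Phi(x^\circ,C)+\frac1\beta\le F(x^*)+n\nu\sqrt d+\frac\rho2+\frac{3d+1}\beta\le F(x^*)+\epsilon .
\]

\emph{Cost.} An iteration takes at most $2D$ rounds, and $T\le\lambda^{11}\sqrt d$. In iteration $k$ an agent broadcasts twice, each time at most $1+m_k$ vectors, where $m_0=0$. Since $\sum_{k\le T}\ell_k\le T(1+\log_2T)\le\lambda T$, it broadcasts $O(\lambda^3T\sqrt d)=O(\lambda^{14}d)$ vectors in total.

The partial sums of slopes have norm at most $n\bar\beta\|C_k\|+1$. The reports have nuclear norm at most $2\lambda^{-7}T\sqrt d+1$. Both bounds, and also $1/\zeta$, are polynomial in $nd/\epsilon$. Hence $O(\lambda)$ bits per entry suffice for the rounding.
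\end{proof}

\section{}
\begin{proof}[Proof of Proposition~\ref{prop}]
Write $\mathrm{poly}$ for $(nd/\epsilon)^{O(1)}$. As long as all earlier evaluations have been accurate, $\|C\|$, $w_0$, $1/w_K$, $\bar\beta$ and $1/\zeta$ are at most $\mathrm{poly}$. By \eqref{kkt}, so are $\|p\|$ and $\|\eta_j\|$.

Build an $m$-ary tree with levels $0,\dots,K$ below its root, and attach an independent Gaussian $G_j$ to each node of level $j$. Let $\hat\E$ denote the average over all leaves. Let $\hat\E_j$ denote the average over the leaves below a node of level $j$. Consider
\[
\min\ \hat\E\Big[h_{K+1}\Big(\sum_j(\sigma_jG_j+\eta_j)\Big)+\sum_j\frac{w_j}2\|\eta_j\|^2\Big]
\]
over labels $\eta_j$ of the nodes that satisfy $\hat\E_{j-1}\eta_j=0$. In the norm $(\sum_j\hat\E\|\eta_j\|^2)^{1/2}$, this problem is $w_K$-strongly convex and $\mathrm{poly}$-smooth.

For the analysis, label the nodes by the exact solutions $\eta_j(G_0,\dots,G_j)$. These satisfy
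\[
\E_{j-1}\eta_j=0,\qquad \E_jp-\E_{j-1}p+w_j\eta_j=0 .
\]
Each empirical conditional average below a node is an unbiased mean over $m$ conditionally independent subtrees. So both equations hold for $\hat\E$ with mean-square error $\mathrm{poly}/m$. Recentering the labels therefore gives a feasible point whose projected gradient has mean square $\mathrm{poly}/m$. By strong convexity, the minimizer on the tree is within mean-square distance $\mathrm{poly}/m$ of the exact labels. It follows that $\hat\E p$ and the symmetric part of $\hat\E[pX\T]$, evaluated at that minimizer, have expected errors $\mathrm{poly}/\sqrt m$.

Take $m=\mathrm{poly}$ large enough for Markov's inequality and a union bound over all $nT$ evaluations. Projected gradient descent solves the problem on the tree to accuracy $1/\mathrm{poly}$ in $\mathrm{poly}$ steps, even with gradient errors of size $1/\mathrm{poly}$. Each step needs $m^{K+1}$ values of $\nabla\hat f$. Each value is a Gaussian average of bounded subgradients. By Hoeffding's inequality, $\mathrm{poly}$ queries estimate it well enough, except with probability $e^{-\mathrm{poly}}$. Since $K=O(\log(nd/\epsilon))$, the claim follows.
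\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put
\[
\tau=2\sqrt{\ln(16(Q+1)d)/d},\qquad L=\lfloor1/(3\tau)\rfloor,\qquad \omega=1/(2L^{3/2}).
\]
We show that $(L-2)D$ rounds are needed, and may assume $L\ge3$. Note that $L\le\sqrt d/6$, so $\epsilon\le\omega/8$.

Let $v_1,\dots,v_L$ be uniformly random orthonormal vectors, and define
\[
\psi_t(x)=\max\{y\T x:\ \|y\|\le1,\ |y\T v_j|\le\tau\text{ for }j\le t\}.
\]
The \emph{wall} is the function $2\tau\psi_L(x)-\omega/2$. The \emph{links} are
\[
l_0(x)=2L\omega-v_1\T x,\qquad l_j(x)=(v_j-v_{j+1})\T x-\omega\quad(1\le j<L).
\]
Choose agents $a$ and $b$ at distance $D$. Let $f_a$ be half the maximum of $0$, the wall and the odd links. Let $f_b$ be defined likewise with the even links. All other objectives are zero. The oracle differentiates the first maximal term in a fixed order, and for $\psi_L$ it uses the maximizer $y$ of least norm.

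All objectives are convex and $1$-Lipschitz. The point $x^*=\omega\sum_j(2L+1-j)v_j$ has norm at most $1$ and makes every link zero. The wall at $x^*$ is at most $4\tau^2L^2\omega-\omega/2<0$. So $F(x^*)=0$ and Assumption~\ref{a:f} holds. At an $\epsilon$-minimizer $x$, the wall and every link are at most $\omega/4$. Summing the links, we obtain
\begin{equation}\label{solution}
v_L\T x\ge\omega,\qquad \tau\psi_L(x)\le3\omega/8 .
\end{equation}

Let $P_t$ be the projection onto the orthogonal complement of $v_1,\dots,v_t$. Call $x$ \emph{$t$-blind} if $|v_j\T x|\le\tau\|P_tx\|$ for all $j>t$. Suppose that $x$ is $t$-blind. The least-norm maximizer $y$ for $\psi_t(x)$ has $P_ty$ equal to a nonnegative multiple of $P_tx$, so it is feasible for $\psi_L$. Hence $\psi_L(x)=\psi_t(x)\ge\|P_tx\|$, with the same least-norm maximizer. Every link $l_j$ with $j>t$ is at most $2\tau\|P_tx\|-\omega$, and so lies strictly below the wall. This has two consequences.
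\begin{itemize}
\item If $t<L$, a $t$-blind point violates \eqref{solution}.
\item At a $t$-blind point, the oracle of $a$ for even $t$, and the oracle of $b$ for odd $t$, agree with a \emph{truncated} oracle that uses only $v_1,\dots,v_t$. The truncated oracle replaces $\psi_L$ by $\psi_t$ and omits the links with $j>t$.
\end{itemize}

Divide the first $(L-2)D$ rounds into phases of $D$ rounds. Simulate the algorithm with truncated oracles. In phase $k$, use the even $t\in\{k,k+1\}$ for $a$ and the odd $t\in\{k,k+1\}$ for $b$. An answer given to one of these agents cannot influence the other within the same phase. So each query of phase $k$ depends only on the algorithm's randomness and on $v_1,\dots,v_t$, where $t\le L-1$ is the index of the querying agent.

Given these data, each $v_j$ with $j>t$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. The query therefore fails to be $t$-blind with probability at most $2Le^{-d\tau^2/4}=L/(8(Q+1)d)$.

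Suppose that the algorithm stops in fewer than $(L-2)D$ rounds, and count the output of $a$ as one more query. With probability at least $3/4$, all of the at most $2Q+1$ queries are blind. In that event the simulation coincides with the true execution, and the output of $a$ is not an $\epsilon$-minimizer. Hence for some choice of $v_1,\dots,v_L$ the output of $a$ is correct with probability at most $1/4$, a contradiction.
\end{proof}

\end{document}
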